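\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{{\bf Deterministic Parallel Algorithms for Submodular Minimization and Matroid Intersection}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random sampling lets an algorithm learn much about a submodular function from a single batch of value queries, and the fastest known parallel algorithms for submodular optimization rely on it. Randomness has been removed from many sequential algorithms in this area, but much less is known about removing it while keeping the number of query rounds small.

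We give an explicit distribution of polynomial support that can replace independent noise in smoothing the Lov\'asz extension of every submodular function. The distribution shifts each element by a linear combination of the digits of its index. We apply it to two problems, and obtain for both deterministic algorithms with polynomially many queries and polylogarithmically many rounds. Let $\gamma>0$ be any small constant. A submodular function on $n$ elements can be minimized up to an $\eps$ fraction of its range in $O((\eps^{-1}\log n)^{2+\gamma})$ rounds. A $(1-\eps)$-approximate maximum common independent set of two matroids can be found in $O(\eps^{-2-\gamma}\log^3 n)$ rounds of rank queries. For constant $\eps$, the earlier deterministic bounds we know of for either problem are polynomial in $n$.
\end{abstract}

\section{Introduction}

A set function $f\colon 2^\cN\to\bR$ is submodular if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B\subseteq\cN$. Cut functions, coverage functions and matroid rank functions are the basic examples. An algorithm usually sees such a function only through a value oracle, which returns $f(S)$ for a set $S$ of its choice. In this model a random set is a powerful tool, since its typical value cannot be read off a description of $f$.

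Buchbinder and Feldman~\cite{BF18} asked whether this tool is really needed. They removed the randomness from two maximization algorithms by storing a distribution of small support explicitly, and they left open the case of algorithms that sample in order to evaluate a continuous extension of $f$. For sequential maximization under a matroid constraint the question now has a good answer: deterministic algorithms come arbitrarily close to the optimal ratio, both for monotone~\cite{BF24} and for general~\cite{CGLSZ26} objectives.

The picture is different for parallel algorithms. Such an algorithm works in \emph{rounds}. In each round it submits polynomially many queries, which may depend on the answers from earlier rounds only. Consider first the minimization of a bounded submodular function up to an additive error $\eps$. The best bound we know of is $\tilde O(n^{1/3}\eps^{-2/3})$ rounds~\cite{CGJS23}, and it is obtained by smoothing the Lov\'asz extension with independent noise. Consider next matroid intersection, which is the maximization of a matroid rank function subject to a matroid constraint. Here a deterministic auction gives a $(1-\eps)$-approximation in few rounds when the optimum contains a constant fraction of the elements~\cite{BT25}, and other instances are reduced to this case by random sampling~\cite{Q24,BT25}. It is natural to ask whether these problems can be approximated in polylogarithmically many rounds with no randomness at all.

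\subsection{Our results}

We answer this question positively for both problems. Smoothing the Lov\'asz extension with independent noise amounts to averaging the multilinear extension along a curve, and the result is evaluated by sampling. Our main observation is that independence is far more than smoothing requires. The Hessian of the Lov\'asz extension is the Laplacian of a weighted graph on the ground set. Hence, its curvature in \emph{every} direction is bounded by its total curvature in a few directions, provided that these directions tell every two elements apart. The digits of the indices of the elements supply such directions. Averaging along them makes the curvature small, and a coarse grid suffices for the average. With about $\log n/\log\log n$ digits, the grid has polynomial size and the loss in smoothness is polylogarithmic. As in~\cite{BF18}, our algorithms hold a small distribution explicitly. Ours, however, is fixed in advance and works for all submodular functions at once.

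Our first result is for minimization. Throughout, $n=|\cN|\ge2$, and the \emph{range} of $f$ is $\max_S f(S)-\min_S f(S)$.

\begin{theorem}\label{thm:min}
Fix $\gamma\in(0,1]$. There is a {\bf deterministic} algorithm that, given $\eps\in(0,1)$ and a submodular function $f$ of range $M$, finds a set $S$ with $f(S)\le\min_{A\subseteq\cN}f(A)+\eps M$. The algorithm uses $O((\eps^{-1}\log n)^{2+\gamma})$ rounds and $(n/\eps)^{O(1/\gamma)}$ value queries.
\end{theorem}

In particular, an integer-valued function of range at most $M$ can be minimized exactly in $O((M\log n)^{2+\gamma})$ rounds. Some polynomial dependence on $1/\eps$ is unavoidable, even with randomness~\cite{CCK21}.

The algorithm of Theorem~\ref{thm:min} also produces a nearly optimal dual solution. For matroid intersection this is a fractional solution, given by explicit lists of bases. We show how to round it in parallel, which yields our second result.

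\begin{theorem}\label{thm:int}
Fix $\gamma\in(0,1]$. There is a {\bf deterministic} algorithm that, given $\eps\in(0,1)$ and two matroids over $\cN$, finds a common independent set whose size is at least $1-\eps$ times the maximum. The algorithm uses $O(\eps^{-2-\gamma}\log^3 n)$ rounds and $n^{O(1/\gamma)}$ rank queries.
\end{theorem}

By the usual reduction, Theorem~\ref{thm:int} also gives a $(1-\eps)$-approximation for welfare maximization when the valuations are matroid rank functions. Both algorithms run in polynomial time, although the degree of the polynomial is large. We stress that our maximization result covers only matroid rank objectives. We do not obtain a deterministic algorithm with polylogarithmically many rounds for maximizing a general monotone submodular function.

\subsection{Previous Results}

The number of query rounds became a central measure in submodular optimization following the work of Balkanski and Singer on maximization~\cite{BS18}. For exact minimization, they proved a lower bound of $\Omega(\log n/\log\log n)$ rounds~\cite{BS20}. Chakrabarty, Chen and Khanna~\cite{CCK21} raised it to $\tilde\Omega(n^{1/3})$, already for integer values of polynomial size and for matroid intersection. On the positive side, deterministic cutting plane methods need $\tilde O(n)$ rounds. Chakrabarty et al.~\cite{CGJS23} gave two algorithms for integer functions bounded by $M$: one with two rounds and $n^{O(M)}$ queries, and a randomized one with $\tilde O(n^{1/3}M^{2/3})$ rounds and polynomially many queries. The second belongs to a line of work that parallelizes convex optimization through random smoothing~\cite{DBW12,BJLLS19}.

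Blikstad~\cite{B22} gave the first algorithm for exact matroid intersection with a sublinear number of rounds. Blikstad and Tu~\cite{BT25} improved the bound to $O(n^{2/3})$ rounds of rank queries. Their tool is an auction that finds a $(1-\eps)$-approximation in $O(n/(\eps^2r))$ rounds, where $r$ is the size of the optimum. The factor $n/r$ can be removed by the randomized sparsification of Quanrud~\cite{Q24}. Auctions have also been used for the problem in the sequential and streaming models~\cite{HK26}. We use the auction of~\cite{BT25} as a subroutine, and only on instances with $n\le2r$. Our rounding merges independent sets in pairs, in the spirit of swap rounding~\cite{CVZ10}.

The work closest to our technique is that of Adamczyk, Ueltzen and Vondr\'ak~\cite{AUV26}. They combine almost orthogonal vectors with a Gaussian comparison inequality of Slepian's type~\cite{S62} to construct universal families of sets for submodular maximization. Chen et al.~\cite{CGLSZ26} use this construction in their deterministic algorithms. The idea that the signs of the second derivatives let low-dimensional noise stand in for independent noise comes from these works. We compare curvatures rather than values. For this purpose the vectors assigned to the elements need only be distinct, which allows a dimension below $\log n$ and a grid that is fine enough for our algorithm.

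\section{Additional Notation}

We write $S+u$ for $S\cup\{u\}$, $f(u\mid S)$ for $f(S+u)-f(S)$, and $\one_S$ for the characteristic vector of $S$. For a vector $x$ we let $x(S)=\sum_{u\in S}x(u)$. Adding a constant to $f$ does not affect our problems, so we assume $f(\varnothing)=0$. The range of $f$ is denoted by $M$; our algorithms do not need to know it.

The \emph{order} of a vector $y\in\bR^\cN$ lists the elements by non-increasing value of $y$, with ties broken by a fixed order. Let $P_u(y)$ be the set of elements that precede $u$ in this order. The \emph{greedy vector} $g(y)$ and the \emph{Lov\'asz extension} $\hat f$ are given by
\[
g(y)(u)=f(u\mid P_u(y))\qquad\text{and}\qquad \hat f(y)=\ip{g(y)}{y}\enspace.
\]
Note that $g(y)$ can be computed with one round of $n$ queries. The following facts are standard~\cite{E70,L83}, and Appendix~\ref{app:omitted} recalls their proofs. The symbols $\vee$ and $\wedge$ stand for the coordinate-wise maximum and minimum.

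\begin{lemma}\label{lem:facts}
The following hold for all $y,z\in\bR^\cN$.
\begin{enumerate}
\item $g(y)(S)\le f(S)$ for every $S\subseteq\cN$.\label{f:base}
\item $\hat f(z)\ge\hat f(y)+\ip{g(y)}{z-y}$.\label{f:sub}
\item If $z\in[0,c]^\cN$, then $\hat f(z)=\int_0^c f(\{u: z(u)>\theta\})\,d\theta$ and $|\hat f(y+z)-\hat f(y)|\le cM$.\label{f:lip}
\item $\hat f(y+c\one_\cN)=\hat f(y)+cf(\cN)$ for all $c\in\bR$, and $\hat f(y\vee z)+\hat f(y\wedge z)\le\hat f(y)+\hat f(z)$.\label{f:lattice}
\end{enumerate}
\end{lemma}

Given a matroid and an order of its elements, the \emph{greedy base} consists of the elements that are not spanned by their predecessors. It can be found with one round of rank queries. The greedy base for the order of a vector $w$ has maximum $w$-weight among all bases. The \emph{truncation} to $k$ of a matroid with rank function $r$ is the matroid with rank function $\min\{r,k\}$. We also use the theorem of Edmonds~\cite{E70} that the maximum size of a common independent set of two matroids over $X$, with rank functions $r_1$ and $r_2$, is $\min_{Y\subseteq X}\{r_1(Y)+r_2(X\setminus Y)\}$.

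\section{Submodular Minimization}\label{sec:min}

This section analyzes Algorithm~\ref{alg:min}, which has an integer parameter $K\ge2$. Let $d=\lceil\log_K n\rceil$ and $D=dK$. Number the elements from $0$ to $n-1$, and let $a_j(u)\in\{0,\dots,K-1\}$ be the $j$-th digit of the number of $u$ in base $K$. This defines vectors $a_1,\dots,a_d\in\bR^\cN$ such that
\begin{equation}\label{eq:separate}
\sum_{j=1}^d\big(a_j(u)-a_j(v)\big)^2\ge1\qquad\text{for every two distinct }u,v\in\cN\enspace.
\end{equation}
For $t\in\bR^d$ we write $\xi(t)=\sum_{j=1}^d t_ja_j$. Observe that $\xi(t)\in[0,cD]^\cN$ whenever $t\in[0,c]^d$.

The algorithm keeps a label for every element. In each iteration it averages the greedy vectors of all the shifts of the labels, and then raises the labels of the elements whose average is negative.

\begin{algorithm}[!ht]
\caption{\textsf{Parallel Minimization}$(f,\eps,K)$}\label{alg:min}
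Let $h$ be the smallest power of $2$ that is at least $12D/\eps$, and let $T=\lceil4Dh/\eps\rceil$.\\
Let $\cD$ be the uniform distribution over $\{0,1,\dots,h^2-1\}^d$, and let $y_0=0$.\\
\For{$i=1$ \KwTo $T$}{
Compute $x_i=\bE_{t\sim\cD}[g(y_{i-1}+\xi(t))]$ exactly, by enumerating $t$.\\
Let $S_i=\{u\in\cN: x_i(u)<0\}$ and $y_i=y_{i-1}+h\one_{S_i}$.
}
\Return{a set of least value among the sets $\{u: y_T(u)>\ell h\}$ for $0\le\ell<T$.}
\end{algorithm}

Our potential function is
\[
\Psi(y)=\bE_{t\sim\cD}[\hat f(y+\xi(t))]\enspace.
\]
We first collect some simple properties.

\begin{observation}\label{obs:min}
For every $1\le i\le T$ and $z\in\bR^\cN$:
\begin{enumerate}
\item $x_i(S_i)\le\min_{A\subseteq\cN}f(A)$.\label{o:dual}
\item $\Psi(z)\ge\Psi(y_{i-1})+\ip{x_i}{z-y_{i-1}}$.\label{o:sub}
\item $|\Psi(z)-\hat f(z)|\le Dh^2M$.\label{o:close}
\end{enumerate}
\end{observation}
\begin{proof}
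For every set $A$ we have $x_i(S_i)\le x_i(A)\le f(A)$, by the choice of $S_i$ and item~\ref{f:base} of Lemma~\ref{lem:facts}. The second claim is the average over $t$ of item~\ref{f:sub} of that lemma, applied to the points $y_{i-1}+\xi(t)$ and $z+\xi(t)$. The third follows from item~\ref{f:lip}, since $\xi(t)\in[0,Dh^2]^\cN$.
\end{proof}

The next lemma is where submodularity is exploited. It says that averaging in the $d$ digit directions bounds the curvature in the direction of every set. Let $\cD'$ be the continuous uniform distribution over $[0,h^2)^d$, and define
\[
\Phi(y)=\bE_{t\sim\cD'}[\hat f(y+\xi(t))]\enspace.
\]
This function is used only in the analysis.

\begin{lemma}\label{lem:curvature}
For every $y\in\bR^\cN$ and $S\subseteq\cN$,
\[
\Phi(y+h\one_S)+\Phi(y-h\one_S)-2\Phi(y)\le2DM\enspace.
\]
\end{lemma}
\begin{proof}
Fix $\eta>0$, and let $F(y)=\bE[\hat f(y+\zeta)]$, where $\zeta$ has an infinitely differentiable density supported in $[0,\eta]^\cN$. Then $F$ is infinitely differentiable and $|F-\hat f|\le\eta M$ everywhere. Since $\eta$ is arbitrary, it suffices to prove the inequality for $\Phi_F(y)=\bE_{t\sim\cD'}[F(y+\xi(t))]$.

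Being an average of translates of $\hat f$, the function $F$ inherits item~\ref{f:lattice} of Lemma~\ref{lem:facts} and the inequality in item~\ref{f:lip}. Let $H$ be the Hessian of $F$ at any point. The first part of item~\ref{f:lattice} implies that every row of $H$ sums to zero, and the second part implies that $H_{uv}\le0$ for $u\ne v$. Thus,
\[
z^\top Hz=\sum_{\{u,v\}}(-H_{uv})\cdot\big(z(u)-z(v)\big)^2\qquad\text{for all }z\in\bR^\cN\enspace,
\]
where the sum is over unordered pairs of distinct elements, and its coefficients are non-negative. For $z=\one_S$ each square is at most $1$. Hence, by~\eqref{eq:separate},
\begin{equation}\label{eq:trace}
\one_S^\top H\one_S\le\sum_{\{u,v\}}(-H_{uv})\le\sum_{j=1}^d a_j^\top Ha_j\enspace.
\end{equation}

Next, we average the $j$-th term on the right over $t_j$. As $a_j\in[0,K]^\cN$, item~\ref{f:lip} gives $|\ip{\nabla F(p)}{a_j}|\le KM$ at every point $p$. Therefore,
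\[
\frac1{h^2}\int_0^{h^2}a_j^\top\,\nabla^2F(p+t_ja_j)\,a_j\;dt_j
=\frac{\ip{\nabla F(p+h^2a_j)-\nabla F(p)}{a_j}}{h^2}\le\frac{2KM}{h^2}\enspace.
\]
This holds for every $p$, and so the bound survives averaging over the other coordinates of $t$. Averaging~\eqref{eq:trace} over $t\sim\cD'$ now shows that, at every point,
\[
\one_S^\top\,\nabla^2\Phi_F\,\one_S\le\frac{2dKM}{h^2}=\frac{2DM}{h^2}\enspace.
\]
In other words, $\varphi(\lambda)=\Phi_F(y+\lambda\one_S)$ obeys $\varphi''\le2DM/h^2$. Consequently, $\varphi(h)+\varphi(-h)-2\varphi(0)\le2DM$.
\end{proof}

We can now show that each step changes the potential almost as a linear function would. The error term below is independent of the step length $h$.

\begin{lemma}\label{lem:step}
For every $1\le i\le T$,
\[
\Psi(y_i)\le\Psi(y_{i-1})+h\cdot x_i(S_i)+6DM\enspace.
\]
\end{lemma}
\begin{proof}
If $t\sim\cD'$, then its coordinate-wise floor $\lfloor t\rfloor$ is distributed according to $\cD$, and $\xi(t)-\xi(\lfloor t\rfloor)\in[0,D]^\cN$. By item~\ref{f:lip} of Lemma~\ref{lem:facts}, it follows that $|\Phi-\Psi|\le DM$ everywhere. Lemma~\ref{lem:curvature} then gives
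\[
\Psi(y_{i-1}+h\one_{S_i})+\Psi(y_{i-1}-h\one_{S_i})-2\Psi(y_{i-1})\le2DM+4DM\enspace.
\]
On the other hand, $\Psi(y_{i-1}-h\one_{S_i})\ge\Psi(y_{i-1})-h\cdot x_i(S_i)$ by item~\ref{o:sub} of Observation~\ref{obs:min}. The two inequalities together yield the lemma.
\end{proof}

The following theorem implies Theorem~\ref{thm:min}.

\begin{theorem}\label{thm:primaldual}
The set $S$ returned by Algorithm~\ref{alg:min} obeys
\[
f(S)\le\frac1T\sum_{i=1}^Tx_i(S_i)+\eps M\le\min_{A\subseteq\cN}f(A)+\eps M\enspace.
\]
For $K=\lceil(2\eps^{-1}\log_2n)^{\gamma/2}\rceil$, the support of $\cD$ has size $(n/\eps)^{O(1/\gamma)}$, and the algorithm uses $O((\eps^{-1}\log n)^{2+\gamma})$ rounds and $(n/\eps)^{O(1/\gamma)}$ queries.
\end{theorem}
\begin{proof}
The coordinates of $y_T$ are multiples of $h$ in $[0,Th]$. By item~\ref{f:lip} of Lemma~\ref{lem:facts}, $\hat f(y_T)$ equals $h$ times the total value of the $T$ sets considered in the last line of the algorithm. Hence,
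\begin{align*}
Th\cdot f(S)\le\hat f(y_T)&\le\Psi(y_T)+Dh^2M\\
&\le\Psi(0)+h\sum_{i=1}^Tx_i(S_i)+6TDM+Dh^2M\\
&\le h\sum_{i=1}^Tx_i(S_i)+6TDM+2Dh^2M\enspace,
\end{align*}
where the second line sums Lemma~\ref{lem:step} over $i$, and the first and last lines use item~\ref{o:close} of Observation~\ref{obs:min} and $\hat f(0)=0$. Divide by $Th$. The choice of parameters guarantees $6D/h\le\eps/2$ and $2Dh/T\le\eps/2$, which proves the first inequality of the theorem. The second one is item~\ref{o:dual} of Observation~\ref{obs:min}.

It remains to count. Let $B=2\eps^{-1}\log_2n>2$, so that $K=\lceil B^{\gamma/2}\rceil\ge2$. Since $d\le2\log_2n$, we have $D/\eps\le KB$ and $h<24KB$. Each iteration takes one round, and so does the last line. The number of rounds is thus $T+1=O(K^2B^2)=O(B^{2+\gamma})$. Moreover, $24\le K^5$ and $B\le K^{2/\gamma}$, so $h\le K^{8/\gamma}$. Using $K^d\le nK$, the size of the support of $\cD$ is
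\[
h^{2d}\le(K^d)^{16/\gamma}\le(nK)^{16/\gamma}=(n/\eps)^{O(1/\gamma)}\enspace.
\]
Each iteration makes $n$ queries for every point of the support, and the last line makes $T$ queries.
\end{proof}

\section{Matroid Intersection}\label{sec:int}

Let $\cM_1$ and $\cM_2$ be matroids over $\cN$ with rank functions $r_1$ and $r_2$, and let $r$ be the maximum size of a common independent set. We may assume $r\ge1$. We may also assume $\eps\ge1/(n+1)$, since this accuracy already forces an optimal solution.

Our algorithm works with sets of \emph{copies} of elements, where an element may have many copies. A set of copies is called independent in $\cM_j$ if its members are copies of distinct elements, and these elements form an independent set of $\cM_j$. A \emph{$q$-packing} is a set $X$ of copies together with two partitions of $X$ into $q$ possibly empty classes, such that the classes of the first partition are independent in $\cM_1$ and those of the second are independent in $\cM_2$. One should think of a $q$-packing as a fractional solution of value $|X|/q$. A $1$-packing is simply a common independent set.

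The plan is to obtain a $q$-packing of large value from Algorithm~\ref{alg:min}, and then to halve $q$ repeatedly. For the first step, let $r_j^k=\min\{r_j,k\}$ and
\[
f_k(S)=r_1^k(S)+r_2^k(\cN\setminus S)-r_2^k(\cN)\enspace.
\]
The function $f_k$ is submodular and $f_k(\varnothing)=0$. Its greedy vector for any order is $\one_{B_1}-\one_{B_2}$, where $B_1$ is the greedy base of the truncation of $\cM_1$ for that order, and $B_2$ is the greedy base of the truncation of $\cM_2$ for the reverse order. Thus, iteration $i$ of Algorithm~\ref{alg:min} on $f_k$ finds $m=h^{2d}$ independent sets of each matroid, one for every $t$ in the support of $\cD$. Let $c^i_j(u)$ be the number of those sets of $\cM_j$ that contain $u$.

We turn these sets into an $m$-packing $X^i$. Create $\min\{c^i_1(u),c^i_2(u)\}$ copies of each element $u$. For $j\in\{1,2\}$, the $j$-th partition has a class for every $t$, and the copies of $u$ are placed in distinct classes whose independent sets contain $u$.

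The second step is summarized by the next lemma, which we prove in Section~\ref{sec:halving}.

\begin{lemma}\label{lem:halve}
Given a $2q$-packing $X$ and $\delta\in(0,1)$, one can deterministically find a $q$-packing of size at least $(1-\delta)|X|/2$, using $O(\delta^{-2})$ rounds of $O(q|X|)$ rank queries each.
\end{lemma}

The complete procedure appears as Algorithm~\ref{alg:int}. Note that $m$ is a power of $2$, and that it does not depend on $k$.

\begin{algorithm}[!ht]
\caption{\textsf{Parallel Intersection}$(\cM_1,\cM_2,\eps)$}\label{alg:int}
\For{every $1\le k\le n$, in parallel,}{
Run Algorithm~\ref{alg:min} on $f_k$ with accuracy $\eps/2$, and with $K$ as in Theorem~\ref{thm:primaldual}.\\
Let $X$ be the largest of the $m$-packings $X^1,\dots,X^T$.\label{line:largest}\\
Apply Lemma~\ref{lem:halve} to $X$ a total of $\log_2m$ times in succession, with $\delta=\eps/(2\log_2m)$.\\
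Let $I_k$ be the resulting $1$-packing.
}
\Return{the largest of the sets $I_k$.}
\end{algorithm}

\begin{lemma}\label{lem:fractional}
For $k=r$, the packing chosen in Line~\ref{line:largest} has size at least $(1-\eps/2)mr$.
\end{lemma}
\begin{proof}
Let $O$ be a common independent set of size $r$. Both truncations have rank exactly $r$, and every set $S$ obeys
\[
0=|O\cap S|+|O\setminus S|-r\le f_r(S)\le r\enspace.
\]
So $f_r$ is non-negative and has range at most $r$. By the first inequality of Theorem~\ref{thm:primaldual}, some iteration $i$ has $x_i(S_i)\ge-\eps r/2$. In this iteration $mx_i=c^i_1-c^i_2$ and $c^i_2(\cN)=mr$. Therefore,
\[
|X^i|=\sum_{u\in\cN}\Big(c^i_2(u)+\min\{c^i_1(u)-c^i_2(u),0\}\Big)=mr+m\cdot x_i(S_i)\ge(1-\eps/2)mr\enspace.\qedhere
\]
\end{proof}

Theorem~\ref{thm:int} is a consequence of the next theorem.

\begin{theorem}
Algorithm~\ref{alg:int} returns a common independent set of size at least $(1-\eps)r$. For constant $\gamma$, it uses $O(\eps^{-2-\gamma}\log^3n)$ rounds and $n^{O(1/\gamma)}$ rank queries.
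\end{theorem}
\begin{proof}
Every $I_k$ is a $1$-packing, and hence a common independent set. By Lemmata~\ref{lem:halve} and~\ref{lem:fractional},
\[
|I_r|\ge\Big(\frac{1-\delta}{2}\Big)^{\log_2m}\cdot(1-\eps/2)mr\ge(1-\eps/2)^2r\ge(1-\eps)r\enspace.
\]
Since $\eps\ge1/(n+1)$, Theorem~\ref{thm:primaldual} gives $m=n^{O(1/\gamma)}$. Algorithm~\ref{alg:min} takes $O((\eps^{-1}\log n)^{2+\gamma})$ rounds, and the halving steps take $O(\delta^{-2}\log m)=O(\eps^{-2}\log^3n)$ rounds in total. As $\gamma\le1$, both bounds are $O(\eps^{-2-\gamma}\log^3n)$. Every packing has at most $mn$ copies, so the number of queries is polynomial in $m$ and $n$.
\end{proof}

\subsection{Halving a Packing}\label{sec:halving}

In this section we prove Lemma~\ref{lem:halve}. Halving a packing is itself a matroid intersection problem. Unlike the original problem, it always has a solution that contains half of its ground set.

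Let $X$ be a non-empty $2q$-packing. Pair up the classes of each partition arbitrarily, and call the union of a pair a \emph{block}. For $j\in\{1,2\}$, let $\cM'_j$ be the matroid over $X$ in which a set is independent if its intersection with every block of the $j$-th partition is independent in $\cM_j$. This is a direct sum of $q$ matroids, each obtained from $\cM_j$ by deleting elements and adding parallel copies. Its rank function $r'_j$ can be evaluated with $q$ simultaneous queries to $r_j$. Any common independent set of $\cM'_1$ and $\cM'_2$, partitioned according to the blocks, is a $q$-packing.

\begin{observation}\label{obs:half}
The matroids $\cM'_1$ and $\cM'_2$ have a common independent set of size $\rho=\lceil|X|/2\rceil$.
\end{observation}
\begin{proof}
Taking one class from each block of the $j$-th partition gives an independent set of $\cM'_j$, and so does taking the remaining classes. Thus, $r'_j(Y)\ge|Y|/2$ for every $Y\subseteq X$. It follows that $r'_1(Y)+r'_2(X\setminus Y)\ge|X|/2$ for every $Y$, and Edmonds's theorem applies.
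\end{proof}

Truncate both matroids to rank $\rho$. They now have a common base $O$, and $|X|\le2\rho$. We run on them the auction of Blikstad and Tu~\cite{BT25}, in the form given as Algorithm~\ref{alg:auction}. For completeness, we include an analysis of the case we need.

\begin{algorithm}[!ht]
\caption{\textsf{Auction}$(\cM'_1,\cM'_2,\delta)$}\label{alg:auction}
Let $w_1=w_2=0$. At all times, $B_j$ denotes the greedy base of $\cM'_j$ for the order of $w_j$.\\
\While{$|B_1\setminus B_2|>\delta\rho$}{
Let $U_2=\{e\in B_1\setminus B_2: w_1(e)+w_2(e)=0\}$ and $U_1=(B_1\setminus B_2)\setminus U_2$.\\
Set $w_1\gets w_1-\one_{U_1}$ and $w_2\gets w_2+\one_{U_2}$, and recompute $B_1$ and $B_2$.
}
\Return{$B_1\cap B_2$.}
\end{algorithm}

\begin{lemma}\label{lem:auction}
Algorithm~\ref{alg:auction} stops after at most $24/\delta^2$ iterations.
\end{lemma}
\begin{proof}
Clearly, $w_1(e)\le0$ and $w_1(e)+w_2(e)\in\{0,1\}$ for every $e$ at all times. We claim that no element ever enters $B_2\setminus B_1$. Consider one iteration, and let $B_1^+$ and $B_2^+$ be the bases after it. An element outside $U_1$ can only lose predecessors in the order of $w_1$, and an element outside $U_2$ can only gain predecessors in the order of $w_2$. Hence,
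\[
B_1\setminus U_1\subseteq B_1^+\qquad\text{and}\qquad B_2^+\setminus U_2\subseteq B_2\enspace.
\]
Let $e\in B_2^+\setminus B_1^+$. Since $U_2\subseteq B_1\setminus U_1\subseteq B_1^+$, we have $e\notin U_2$, and so $e\in B_2$. In particular $e\notin U_1$, which together with $e\notin B_1^+$ gives $e\notin B_1$. This proves the claim.

By the claim, the weights of an element of $B_2\setminus B_1$ have never been updated, and are zero. Since $B_1$ and $B_2$ are bases of maximum weight, at all times
\[
0\le w_1(O)+w_2(O)\le w_1(B_1)+w_2(B_2)\le|B_1\cap B_2|-\sum_{e\in B_1\setminus B_2}|w_1(e)|\enspace.
\]
The last sum is therefore at most $\rho$. Call an element $e$ \emph{cheap} if $|w_1(e)|<2/\delta$. At most $\delta\rho/2$ elements of $B_1\setminus B_2$ are not cheap, so every iteration updates more than $\delta\rho/2$ cheap elements. Every second update of $e$ increases $|w_1(e)|$ by one, so $e$ is updated at most $2\lceil2/\delta\rceil\le6/\delta$ times while it is cheap. The number of iterations is thus at most $(6|X|/\delta)/(\delta\rho/2)\le24/\delta^2$.
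\end{proof}

When the auction stops, $B_1\cap B_2$ is a common independent set of size at least $(1-\delta)\rho\ge(1-\delta)|X|/2$. Each computation of $B_1$ and $B_2$ takes one round of $O(q|X|)$ queries to the original matroids. This completes the proof of Lemma~\ref{lem:halve}.

\section{Conclusions}

We have shown that a fixed distribution of polynomial support smooths the Lov\'asz extension of every submodular function. As a result, approximate submodular minimization and approximate matroid intersection need neither randomness nor more than polylogarithmically many rounds.

The main question we leave open is whether the same is true for maximizing a general monotone submodular function, even under a cardinality constraint. Our argument for matroid intersection depends on a convex relaxation whose solution is an average of integral objects. For a general objective the greedy vectors may spread their value thinly over many elements, and we do not know how to round them. It would also be interesting to reduce the dependence on $1/\eps$ to nearly linear, and to bring the number of queries close to linear without increasing the number of rounds.

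\appendix

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:facts}]
By submodularity,
\[
g(y)(S)=\sum_{u\in S}f(u\mid P_u(y))\le\sum_{u\in S}f(u\mid P_u(y)\cap S)=f(S)\enspace,
\]
with equality when $S$ is a prefix of the order of $y$. This proves item~\ref{f:base}, and shows that $g(y)(\cN)=f(\cN)$. Adding a constant to all the coordinates of $y$ does not change its order, so the first part of item~\ref{f:lattice} follows.

For $z\in[0,c]^\cN$, let $Z_\theta=\{u: z(u)>\theta\}$. Then
\begin{equation}\label{eq:levels}
\ip{g(y)}{z}=\int_0^cg(y)(Z_\theta)\,d\theta\le\int_0^cf(Z_\theta)\,d\theta\enspace.
\end{equation}
Equality holds for $y=z$, because every $Z_\theta$ is a prefix of the order of $z$. This gives the integral formula of item~\ref{f:lip}, as well as the inequality $\ip{g(y)}{z}\le\hat f(z)$ for non-negative $z$. Adding $c\one_\cN$ to $z$ changes both sides of the last inequality by $cf(\cN)$, so it holds for all $z$. Since $\hat f(y)=\ip{g(y)}{y}$, this is item~\ref{f:sub}.

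For every set $S$ we have $g(y)(S)\le f(S)-f(\varnothing)\le M$, and also
\[
g(y)(S)=f(\cN)-g(y)(\cN\setminus S)\ge f(\cN)-f(\cN\setminus S)\ge-M\enspace.
\]
By the equality in~\eqref{eq:levels}, $|\ip{g(y)}{z}|\le cM$ for all $y\in\bR^\cN$ and $z\in[0,c]^\cN$. Item~\ref{f:sub} gives
\[
\ip{g(y)}{z}\le\hat f(y+z)-\hat f(y)\le\ip{g(y+z)}{z}\enspace,
\]
which completes the proof of item~\ref{f:lip}.

For the second part of item~\ref{f:lattice}, we may add the same constant to $y$ and $z$, and thus assume that both are non-negative. The level sets of $y\vee z$ and $y\wedge z$ are the unions and intersections of the corresponding level sets of $y$ and $z$. The claim follows by applying submodularity inside the integral of item~\ref{f:lip}.
\end{proof}

\end{document}
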